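\documentclass[reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{qst}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\sys}{\mathrm{sys}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\U}{\mathrm{U}}

\begin{document}

\title{Symmetric convex Zoll domains are symplectic balls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{53D35, 53D10, 37J46, 52A20}
\keywords{Zoll contact form, Besse contact form, periodic Reeb flow,
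convex domain, systolic ratio}

\begin{abstract}
A Reeb flow is Zoll if it defines a free circle action. We prove that a
smooth, centrally symmetric convex domain in $\R^{2n}$ with Zoll boundary is
symplectomorphic to a ball, and that its boundary is strictly contactomorphic
to a round sphere. This holds in every dimension and without any pinching
assumption. More generally, a convex domain is symplectomorphic to an
ellipsoid as soon as its Reeb flow is linear at one positive time not
exceeding half the systole. The conjugacy is built from the first Fourier
coefficient of the orbits, which we control by a sharp inequality for paths
of symplectic matrices.

As an application, a symmetric strongly convex domain is a symplectic ball if
it locally maximizes the systolic ratio, or if its first $n$ Ekeland--Hofer
spectral invariants agree.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

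By a \emph{convex domain} we mean a compact convex set
$K\subset\R^{2n}=\C^n$ with smooth boundary $\Sigma$ and with the origin in
its interior. It is \emph{strongly convex} if $\Sigma$ has positive principal
curvatures. The primitive $\lambda=\frac12\sum_j(x_j\,dy_j-y_j\,dx_j)$ of the
standard symplectic form $\omega$ restricts to a contact form on $\Sigma$. We
write $\phi_t$ for its Reeb flow and $\sys(K)$ for the least period of a
closed orbit. A contact form is \emph{Besse} if every Reeb orbit closes up,
and \emph{Zoll} if moreover the minimal period does not depend on the orbit.
We use the same words for the domain $K$.

The Boothby--Wang theorem \cite{BW} and its orbifold version \cite{BG,KL}
describe Zoll and Besse forms in terms of their symplectic orbit spaces. In
dimension three Kegel and Lange \cite{KL} combined this description with work
of Cristofaro-Gardiner and Mazzucchelli \cite{CGM} to classify Besse forms on
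closed manifolds up to strict contactomorphism. On $S^3$ only boundaries of
ellipsoids occur, see \cite{MR}, and every Zoll domain in $\R^4$ is a
symplectic ball \cite{ABHS}.

In higher dimensions the orbit space is itself the difficulty. For a Zoll
domain it is a symplectic manifold homotopy equivalent to $\CP^{n-1}$. Taubes'
uniqueness theorem for symplectic forms on $\CP^2$ \cite{Taubes} has no known
analogue beyond that dimension. Mazzucchelli and Radeschi \cite{MR} showed that
strongly convex Besse domains share several homological and spectral
properties of ellipsoids, and they recorded the uniqueness of Zoll contact
spheres as an open problem. The same problem arises in systolic geometry. Zoll
forms are exactly the local maximizers of the systolic ratio \cite{APB,AB},
and one would like to know whether Zoll domains are symplectic balls. For
domains close to the ball this is true \cite{AB,ABE}.

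We solve this problem, in all dimensions, for convex domains that are
centrally symmetric. This is the class of domains for which Viterbo's systolic
inequality implies Mahler's conjecture \cite{AKO}. In fact, invariance under
any nontrivial root of unity is enough. We denote by $B(T)$ the ball
$\{\pi|z|^2\leq T\}$.

\begin{thm}\label{thm:zoll}
Let $K\subset\C^n$ be a convex domain with $K=-K$ or, more generally, with
$K=e^{2\pi i/q}K$ for some integer $q\geq2$. Suppose that $K$ is Zoll with
minimal period $T$. Then there is a compactly supported Hamiltonian
diffeomorphism $\psi$ of $\C^n$ such that $\psi(K)=B(T)$, and
$\psi^*\lambda=\lambda$ near $\Sigma$.
\end{thm}

A few comments on the statement are in order.
\begin{itemize}
\item The restriction of $\psi$ to $\Sigma$ is a strict contactomorphism onto
the round sphere. Hence the Reeb flow is smoothly conjugate to the Hopf flow,
and the orbit space is symplectomorphic to $\CP^{n-1}$ with a multiple of the
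Fubini--Study form.
\item The curvature of $\Sigma$ is allowed to vanish, and $K$ need not be
close to an ellipsoid.
\item The map $\psi$ cannot in general be taken linear near $\Sigma$. The
domains in the theorem form an infinite-dimensional family, see
Section~\ref{sub:examples}.
\end{itemize}

The symmetry enters only through the identity $\phi_{T/q}=e^{2\pi i/q}$, which
we prove in Section~\ref{sub:symmetric}. Theorem~\ref{thm:zoll} is then a
special case of the following criterion, which also applies to Besse flows
with several periods and to flows that are not periodic.

\begin{thm}\label{thm:linear}
Let $K\subset\C^n$ be a convex domain. Suppose that $\phi_\tau$ is the
restriction of a real linear map for some $0<\tau\leq\sys(K)/2$. Then there is
a compactly supported Hamiltonian diffeomorphism $\psi$ of $\C^n$ such that
$\psi(K)$ is an ellipsoid centered at the origin, and $\psi^*\lambda=\lambda$
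near $\Sigma$.
\end{thm}

We describe the proof in the case where $K=-K$ is Zoll with period $2\pi$.
Extend the flow homogeneously to $\C^n$ and assign to each point the first
Fourier coefficient of its orbit,
\[
F(x)=\frac1{2\pi}\int_0^{2\pi}e^{-it}\phi_t(x)\,dt .
\]
This is the average from Bochner's linearization theorem \cite{Bochner}. It
intertwines $\phi_t$ with the Hopf flow, but a priori it is invertible only
when the two flows are $C^1$-close. We show that convexity and symmetry force
\begin{equation}\label{eq:intro}
\omega(a,b)\leq\frac{\pi^2}{16}\,\bigl|dF_x(a)-i\,dF_x(b)\bigr|^2
\qquad\text{for all }x\neq0\text{ and }a,b\in\C^n .
\end{equation}
It follows that $F$ is a diffeomorphism of $\C^n\setminus\{0\}$ and that
$\omega$ tames the complex structure $F^*i$. The segment from $\omega$ to
$F^*\omega$ then consists of invariant symplectic forms, and Moser's method
\cite{Moser} applies. We obtain \eqref{eq:intro} by testing the second
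variation of Clarke's dual action \cite{Clarke} on an infinite family of
paths and summing the results with suitable weights.

Theorem~\ref{thm:zoll} turns two known characterizations of the Zoll property
into characterizations of the ball. Here $c_0(K)\leq c_1(K)\leq\cdots$ are the
Ekeland--Hofer spectral invariants, indexed as in \cite{GGM,MR}. The
\emph{systolic ratio} of a contact form on $\Sigma$ is the $n$-th power of its
least period divided by its contact volume.

\begin{cor}\label{cor:equivalences}
For a centrally symmetric, strongly convex domain $K\subset\R^{2n}$ the
following are equivalent.
\begin{enumerate}
\item $K$ is Zoll.
\item $c_0(K)=c_{n-1}(K)$.
\item $\lambda|_\Sigma$ is a $C^3$-local maximizer of the systolic ratio among
contact forms on $\Sigma$.
\item A symplectomorphism of $\R^{2n}$ maps $K$ onto a ball.
\end{enumerate}
\end{cor}

Normalized symplectic capacities do not all agree on general convex bodies
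\cite{HO}, but they do agree near the ball \cite{ABE}. The latter statement
carries over to our domains.

\begin{cor}\label{cor:capacities}
Let $K$ be as in Theorem~\ref{thm:zoll}. Then all normalized symplectic
capacities coincide on every smooth domain that is sufficiently $C^2$-close
to $K$.
\end{cor}

Our argument does not cover convex Zoll domains without symmetry, for the
reason explained in Remark~\ref{rem:symmetry}. We therefore leave the
following open.

\begin{qst}
Does Theorem~\ref{thm:zoll} hold for $q=1$?
\end{qst}

\section{Convex Reeb flows}\label{sec:convex}

In this section we fix notation, give examples, and determine the linear map
$\phi_\tau$ in the situation of each of the two theorems.

Let $J$ be multiplication by $i$ on $\R^{2n}=\C^n$ and let
$\langle\cdot,\cdot\rangle$ be the Euclidean product. Then
$\omega(a,b)=\langle Ja,b\rangle=\mathrm{Im}\sum_j\bar a_jb_j$ and
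$\lambda_x=\frac12\omega(x,\cdot)$. Given a convex domain $K$, let $H$ be the
positively $2$-homogeneous function with $K=\{H\leq1\}$. It is convex, smooth
away from the origin, and has a Lipschitz gradient. Homogeneity gives
\begin{equation}\label{eq:euler}
\langle\nabla H(x),x\rangle=2H(x),\qquad\nabla^2H(x)\,x=\nabla H(x).
\end{equation}
The Hamiltonian vector field $X_H=J\nabla H$ satisfies $\lambda(X_H)=H$, so it
restricts to the Reeb vector field on $\Sigma$. From now on $\phi_t$ denotes
its flow on $\R^{2n}$. We call a map \emph{homogeneous} if it commutes with
multiplication by positive numbers. The maps $\phi_t$ are homogeneous, and
every homogeneous symplectomorphism of $\R^{2n}\setminus\{0\}$ preserves
$\lambda$.

\subsection{Geometric examples}\label{sub:examples}
The ellipsoid $E(a_1,\ldots,a_n)$ corresponds to $H=\sum_j\pi|z_j|^2/a_j$. Its
flow multiplies $z_j$ by $e^{2\pi it/a_j}$, so it is Besse if all ratios
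$a_j/a_k$ are rational, and Zoll if it is a ball. Let $g$ be the time-$\tau$
map of this flow, where $0<2\tau\leq\min_ja_j$. Let $G$ be any $g$-invariant,
positively $2$-homogeneous smooth function on $\R^{2n}\setminus\{0\}$. For
small times the Hamiltonian flow of $G$ moves the ellipsoid through strongly
convex domains which satisfy the hypothesis of Theorem~\ref{thm:linear}.
Taking the ball and $g=-1$, we obtain centrally symmetric Zoll domains from
arbitrary smooth functions on $\mathbb{RP}^{2n-1}$.

\subsection{The dual action}\label{sub:dual}
Let $H^*(u)=\max_x(\langle u,x\rangle-H(x))$ be the Legendre transform of $H$.
It is convex, positively $2$-homogeneous and positive away from the origin.
Fenchel's inequality says that
\begin{equation}\label{eq:fenchel}
H^*(u)+H(x)-\langle u,x\rangle\geq0,\quad
\text{with equality if and only if }u=\nabla H(x).
\end{equation}
In particular, $H^*(\nabla H(x))=H(x)$ by \eqref{eq:euler}.

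Let $g\in\U(n)$ and $\tau>0$. A \emph{$g$-path} is a curve
$y\in W^{1,2}([0,\tau],\R^{2n})$ with $y(\tau)=gy(0)$. We set
\[
\cA(y)=\frac12\int_0^\tau\omega(y,\dot y)\,dt,\qquad
\cE(y)=\int_0^\tau H^*(-J\dot y)\,dt .
\]
For a translated orbit segment $y(t)=\phi_t(x)-c$, $0\leq t\leq\tau$, these
integrals are
\begin{equation}\label{eq:segment}
\cE(y)=\tau H(x),\qquad
\cA(y)=\tau H(x)-\tfrac12\,\omega\bigl(c,\phi_\tau(x)-x\bigr).
\end{equation}
The next lemma is Clarke's principle \cite{Clarke} with a twisted boundary
condition, cf.~\cite{JL}. Since we do not assume strong convexity, we include
a proof in the appendix, Section~\ref{sec:appendix}.

\begin{lem}\label{lem:clarke}
Suppose that $\phi_t(x)\neq gx$ for all $x\neq0$ and $0<t<\tau$. Then
$\cA(y)\leq\cE(y)$ for every $g$-path $y$ on $[0,\tau]$. If equality holds and
$1-g$ is invertible, then $\dot y=X_H(y)$.
\end{lem}

\begin{lem}\label{lem:angles}
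Suppose that $g=\phi_\tau$ is linear and that $0<\tau\leq\sys(K)/2$. Then,
after a linear symplectic change of coordinates,
$g=\mathrm{diag}(e^{i\theta_1},\ldots,e^{i\theta_n})$ with $0<\theta_j\leq\pi$.
\end{lem}

\begin{proof}
The map $g$ is symplectic and preserves $K$, so it lies in a compact subgroup
of $\Sp(2n)$. After a linear symplectic change of coordinates it is therefore
unitary and diagonal. It does not have the eigenvalue $1$, because
$\tau<\sys(K)$.

Suppose that $gx=e^{i\theta}x$ with $x\neq0$ and
$\theta\in(0,2\pi)\setminus\{\pi\}$. Put $c=e^{i\theta}(1+e^{i\theta})^{-1}x$
and $y(t)=\phi_{\min(t,\tau)}(x)-c$ for $0\leq t\leq2\tau$. Then $y$ is a
$g^2$-path. Lemma~\ref{lem:clarke} applies to $g^2$ and $2\tau$, since an
equation $\phi_t(z)=g^2z=\phi_{2\tau}(z)$ with $z\neq0$ and $0<t<2\tau$ would
produce a closed orbit of period $2\tau-t<\sys(K)$. The constant part of $y$
contributes to neither $\cA$ nor $\cE$, so \eqref{eq:segment} gives
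\[
0\leq\omega(c,gx-x)=\tan(\theta/2)\,|x|^2 .
\]
Hence $\theta<\pi$.
\end{proof}

\subsection{Symmetric Zoll flows}\label{sub:symmetric}
Akopyan and Karasev \cite{AK} studied the symmetry of shortest closed
characteristics by cutting them into arcs and symmetrizing each arc. The next
proof begins with their argument. A retraction at the end takes care of
domains that are not strictly convex.

\begin{prop}\label{prop:symmetric}
Let $K$ be a convex Zoll domain with minimal period $T$ which is invariant
under $\zeta=e^{2\pi i/q}$, $q\geq2$. Then $\phi_{T/q}=\zeta$.
\end{prop}

\begin{proof}
Put $\tau=T/q$. The flow commutes with $\zeta$, so $\phi_t(x)=\zeta x$ implies
$\phi_{qt}(x)=x$. Hence Lemma~\ref{lem:clarke} applies to $\zeta$ and $\tau$.

Let $x\in\Sigma$. For $j\in\Z/q\Z$ set
\[
p_j=\phi_{j\tau}(x),\qquad c_j=\frac{p_{j+1}-\zeta p_j}{1-\zeta},\qquad
y_j(t)=\phi_t(p_j)-c_j\quad(0\leq t\leq\tau).
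\]
Each $y_j$ is a $\zeta$-path. Write $p_j=\sum_{k=1}^q\zeta^{jk}v_k$ with
$v_k\in\C^n$, and let $\beta=\pi/q$. We have
\[
\frac{\zeta^k-\zeta}{1-\zeta}
=-\frac{\sin((k-1)\beta)}{\sin\beta}\,e^{ik\beta},\qquad
\zeta^k-1=2i\sin(k\beta)\,e^{ik\beta}.
\]
Together with \eqref{eq:segment} this yields
\begin{align*}
\sum_j\bigl(\cA(y_j)-\cE(y_j)\bigr)
&=-\frac12\sum_j\omega(c_j,p_{j+1}-p_j)\\
&=q\sum_{k=1}^q\frac{\sin((k-1)\beta)\sin(k\beta)}{\sin\beta}\,|v_k|^2\geq0 .
\end{align*}
By Lemma~\ref{lem:clarke} no summand on the left is positive. So all of them
vanish, and $y_0$ is an orbit of $X_H$. It lies on $\Sigma$, because
$\tau H(y_0(0))=\cE(y_0)=\tau$. Therefore
\[
r(x):=y_0(0)=\frac{x-\phi_\tau(x)}{1-\zeta}
\]
belongs to $S=\{z\in\Sigma\mid\phi_\tau(z)=\zeta z\}$. The map
$r\colon\Sigma\to S$ is continuous and is the identity on $S$.

Suppose that $S\neq\Sigma$. Then the inclusion of $S$ into the sphere $\Sigma$
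is null-homotopic, and composing with $r$ shows that $S$ is contractible. On
the other hand, $S$ is the fixed point set of the finite order diffeomorphism
$\zeta^{-1}\phi_\tau$, hence a closed manifold. A contractible closed manifold
is a point, whereas $S$ contains a Reeb orbit. Thus $S=\Sigma$.
\end{proof}

\section{Minimal symplectic paths}\label{sec:paths}

In this section we prove \eqref{eq:intro} in the generality needed for
Theorem~\ref{thm:linear}. We work on the interval $[0,\pi]$. Fix numbers
$\alpha_1,\ldots,\alpha_n\in(0,1]$, let $R(t)\in\U(n)$ rotate the $j$-th
coordinate plane by the angle $\alpha_jt$, and put $g=R(\pi)$. Since $1-g$ is
invertible, for each $u\in L^2([0,\pi],\R^{2n})$ there is a unique $g$-path
$y=Pu$ with $-J\dot y=u$. The operator $P$ is bounded, and integration by
parts shows that it is symmetric for the $L^2$-product $(\cdot,\cdot)$. We have
$\cA(Pu)=\frac12(Pu,u)$.

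\subsection{The second variation}\label{sub:second}
Let $\Phi\colon[0,\pi]\to\Sp(2n)$ be a $C^1$-path with $\Phi(0)=1$ and
$\Phi(\pi)=g$. Write $\dot\Phi=JA\Phi$ with symmetric matrices $A(t)$. We call
$\Phi$ \emph{minimal} if
\begin{equation}\label{eq:minimal}
(PA\eta,A\eta)\leq(\eta,A\eta)\qquad
\text{for all continuous }\eta\colon[0,\pi]\to\R^{2n}.
\end{equation}

\begin{lem}\label{lem:minimal}
Let $K$ be a convex domain with $\phi_\pi=g$ and $\sys(K)\geq\pi$. Then
$t\mapsto d\phi_t(x)$, $0\leq t\leq\pi$, is minimal for every $x\neq0$.
\end{lem}

\begin{proof}
Lemma~\ref{lem:clarke} applies to $g$ and $\pi$, since $\phi_t(z)=\phi_\pi(z)$
with $z\neq0$ and $0<t<\pi$ would contradict $\sys(K)\geq\pi$. Let
$\gamma(t)=\phi_t(x)$, so that $A=\nabla^2H(\gamma)$. For small $\varepsilon$
put $z_\varepsilon=\gamma+\varepsilon\eta$ and
$u_\varepsilon=\nabla H(z_\varepsilon)$. The function
\[
D(\varepsilon)=\cE(Pu_\varepsilon)-\cA(Pu_\varepsilon)
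=\int_0^\pi H(z_\varepsilon)\,dt-\tfrac12(Pu_\varepsilon,u_\varepsilon)
\]
is smooth, and it is nonnegative by Lemma~\ref{lem:clarke}. As $\gamma$ is a
$g$-path, we have $Pu_0=\gamma$, and $D(0)=0$ by \eqref{eq:segment}. Hence
$D''(0)\geq0$. The second identity in \eqref{eq:euler} gives
\[
D'(\varepsilon)
=\bigl(z_\varepsilon-Pu_\varepsilon,\nabla^2H(z_\varepsilon)\eta\bigr).
\]
The first entry vanishes at $\varepsilon=0$, so
$D''(0)=(\eta-PA\eta,A\eta)$.
\end{proof}

\subsection{The first Fourier coefficient}\label{sub:fourier}
The following estimate is the main step of the paper.

\begin{prop}\label{prop:key}
Let $\Phi$ be minimal and let $L=\frac1\pi\int_0^\pi R(t)^{-1}\Phi(t)\,dt$. Then
\begin{equation}\label{eq:key}
\omega(a,b)\leq\frac{\pi^2}{16}\,|La-JLb|^2\qquad
\text{for all }a,b\in\R^{2n}.
\end{equation}
\end{prop}

\begin{proof}
We work in $V=\R^{2n}\otimes_\R\C$. Within this proof $i$ is the scalar of the
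complexification, not the map $J$. All real operators are extended complex
linearly, and the inner products are extended to Hermitian ones. Both sides of
\eqref{eq:minimal} are given by real symmetric operators, so
\eqref{eq:minimal} also holds for $V$-valued $\eta$.

There is an orthogonal splitting $V=V^+\oplus V^-$ with $J=\pm i$ on $V^\pm$.
The components of a real vector $w$ satisfy $|w^\pm|^2=\frac12|w|^2$. For real
$a,b$ we have $(a-ib)^\pm=(a\mp Jb)^\pm$, and therefore
\begin{equation}\label{eq:components}
|(a-ib)^\pm|^2=\tfrac12|a\mp Jb|^2,\qquad
|(a-ib)^+|^2-|(a-ib)^-|^2=2\omega(a,b).
\end{equation}
Choose orthonormal bases $e_1^\pm,\ldots,e_n^\pm$ of $V^\pm$ with
$R(t)e_j^\pm=e^{\pm i\alpha_jt}e_j^\pm$. The functions
\[
e^{i\nu t}e_j^\pm,\qquad\nu\in\pm\alpha_j+2\Z,\quad1\leq j\leq n,
\]
form an orthogonal basis of $L^2([0,\pi],V)$. They are $g$-paths and
eigenfunctions of $-J\frac{d}{dt}$ with eigenvalue $\pm\nu$, so $P$ multiplies
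them by $\pm1/\nu$. Note that the frequencies $\nu$ stay a positive distance
away from $2\Z$.

Let $\xi(t)=\Phi(t)(a-ib)$ and expand it in this basis:
\[
\xi(t)=\sum_\nu e^{i\nu t}(\xi_\nu^++\xi_\nu^-),\qquad\xi_\nu^\pm\in V^\pm,
\qquad h_\nu:=|\xi_\nu^+|^2-|\xi_\nu^-|^2 .
\]
Since $\Phi(t)$ is symplectic, \eqref{eq:components} and Parseval's identity
give
\begin{equation}\label{eq:parseval}
\sum_\nu h_\nu=2\omega(a,b).
\end{equation}
The only element of $\alpha_j+2\Z$ in $(0,1]$ is $\alpha_j$, and the
coefficient of $e^{i\alpha_jt}e_j^+$ in $\xi$ is the $e_j^+$-component of
$L(a-ib)$. Hence
\begin{equation}\label{eq:lowest}
\sum_{0<\nu\leq1}|\xi_\nu^+|^2=|(La-iLb)^+|^2=\tfrac12|La-JLb|^2 .
\end{equation}

The curve $\xi$ is a $g$-path with $-J\dot\xi=A\xi$, that is, $\xi=PA\xi$. Thus
$A\xi=\sum_\nu\nu e^{i\nu t}(\xi_\nu^+-\xi_\nu^-)$, and in particular
$\sum_\nu\nu^2|h_\nu|<\infty$. For $m\in2\Z$ we apply \eqref{eq:minimal} to
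$\eta=e^{-imt}\xi$. Multiplication by $e^{-imt}$ permutes our basis and
commutes with $A(t)$, so we obtain
\[
\sum_\nu\frac{\nu^2}{\nu-m}\,h_\nu\leq\sum_\nu\nu h_\nu,
\qquad\text{that is,}\qquad
\sum_\nu\frac{m\nu}{m-\nu}\,h_\nu\geq0 .
\]
For even $m\neq0$ the number $m(m-1)$ is positive, and dividing by it gives
\begin{equation}\label{eq:test}
\sum_\nu\frac{\nu}{(m-1)(m-\nu)}\,h_\nu\geq0,\qquad m\in2\Z\setminus\{0\}.
\end{equation}

We now add these inequalities. Define
\[
f(\nu)=\sum_{m\in2\Z}\frac{\nu}{(m-1)(m-\nu)},\qquad\nu\in\R\setminus2\Z .
\]
The term with $m=0$ equals $1$. By the Cauchy--Schwarz inequality, the
absolute values of the terms add up to $O(|\nu|)$ on our set of frequencies.
We may therefore sum \eqref{eq:test} over $m$ and interchange the sums, which
gives
\begin{equation}\label{eq:summed}
\sum_\nu h_\nu\leq\sum_\nu f(\nu)\bigl(|\xi_\nu^+|^2-|\xi_\nu^-|^2\bigr).
\end{equation}
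We have $f(1)=\sum_{m\in2\Z}(m-1)^{-2}=\pi^2/4$. For $\nu\neq1$ the partial
fraction expansion of the cotangent yields
\[
f(\nu)=\frac{\nu}{1-\nu}\sum_{m\in2\Z}\Bigl(\frac1{m-1}-\frac1{m-\nu}\Bigr)
=\frac\pi2\cdot\frac{\nu}{1-\nu}\,\cot\frac{\pi\nu}2 .
\]
The factor $\nu/(1-\nu)$ is negative outside $[0,1]$. This determines the
signs of the terms on the right of \eqref{eq:summed}.
\begin{itemize}
\item If $\xi_\nu^-\neq0$, then $\nu\in[-1,0)+2\Z$. Either $\nu=1$, or
$\nu\notin[0,1]$ and $\cot(\pi\nu/2)\leq0$. In both cases $f(\nu)\geq0$.
\item If $\xi_\nu^+\neq0$, then $\nu\in(0,1]+2\Z$ and $\cot(\pi\nu/2)\geq0$. So
$f(\nu)\leq0$ unless $\nu\in(0,1]$.
\item On $(0,1]$ we have $f\leq f(1)$, because the $m$-th term of $f$ has
derivative $\frac{m}{m-1}(m-\nu)^{-2}\geq0$.
\end{itemize}
Thus the right side of \eqref{eq:summed} is at most
$\frac{\pi^2}4\sum_{0<\nu\leq1}|\xi_\nu^+|^2$. In view of \eqref{eq:parseval}
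and \eqref{eq:lowest} this proves \eqref{eq:key}.
\end{proof}

\subsection{Taming}\label{sub:taming}
To extend the conjugacy over the interior of $K$ we will need to deform it to
a linear map. We therefore state the consequences of \eqref{eq:key} for a
family of averages.

\begin{lem}\label{lem:taming}
Let $\Phi$ be minimal and $s\in[0,1]$. Then
$L_s=\frac1\pi\int_0^\pi R(t)^{-1}\Phi(st)\,dt$ is invertible, and the form
$(1-r)\omega+rL_s^*\omega$ is nondegenerate for every $r\in[0,1]$.
\end{lem}

\begin{proof}
Let $\sigma$ be an increasing diffeomorphism of $[0,\pi]$. The path
$\Phi\circ\sigma$ is generated by $A_\sigma=\dot\sigma\cdot(A\circ\sigma)$, and
$PA_\sigma(\eta\circ\sigma)=(PA\eta)\circ\sigma$. A change of variables in
\eqref{eq:minimal} shows that $\Phi\circ\sigma$ is minimal. Choose
$s_k\in(0,1]$ converging to $s$. The diffeomorphisms
$\sigma_k(t)=s_kt+(1-s_k)\pi(t/\pi)^k$ converge to $st$ for every $t<\pi$. By
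Proposition~\ref{prop:key} for $\Phi\circ\sigma_k$ and dominated convergence,
$L_s$ satisfies \eqref{eq:key}.

If $L_sa=0$, then $c\,\omega(a,b)\leq\frac{\pi^2}{16}|L_sb|^2$ for all $c\in\R$
and all $b$, so $a=0$. Hence $L_s$ is invertible, and $I=L_s^{-1}JL_s$ is a
complex structure. Let $b\neq0$. Inserting $a=Ib-\varepsilon Jb$ into
\eqref{eq:key} gives
\[
\omega(b,Ib)\geq\varepsilon|b|^2-\frac{\pi^2}{16}\,\varepsilon^2|L_sJb|^2,
\]
and the right side is positive for small $\varepsilon>0$. Also
$(L_s^*\omega)(b,Ib)=|L_sb|^2>0$. So every convex combination of $\omega$ and
$L_s^*\omega$ tames $I$, and is therefore nondegenerate.
\end{proof}

The constant in \eqref{eq:key} is optimal. Indeed, if all $\alpha_j$ equal $1$,
then $L_0=-\frac2\pi J$ is a limit of the averages in
Proposition~\ref{prop:key}, and it gives equality for $b=Ja$. For $n=1$,
$\alpha_1=1$ and unitary $\Phi$, the proposition bounds the modulus of the
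first Fourier coefficient of an odd, orientation preserving circle
diffeomorphism from below by $2/\pi$. Scalar bounds of this kind are known from
the theory of harmonic maps of the disc, see \cite{Hall} and
\cite[Chapter~4]{Duren}.

\section{Proof of the main results}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
Dilating $K$ rescales time, so we may assume that $\tau=\pi$. By
Lemma~\ref{lem:angles} there are linear symplectic coordinates in which
$\phi_\pi=R(\pi)$, with $R$ as in Section~\ref{sec:paths}. We use these
coordinates and work on $W=\R^{2n}\setminus\{0\}$. For $s\in[0,1]$ define the
homogeneous map
\[
F_s(x)=\frac1\pi\int_0^\pi R(t)^{-1}\phi_{st}(x)\,dt .
\]
It depends smoothly on $(s,x)\in[0,1]\times W$, and $F_0$ is linear. Since
$R(t)^{-1}\phi_t(x)$ is $\pi$-periodic in $t$, we have
\begin{equation}\label{eq:equivariance}
F_1\circ\phi_t=R(t)\circ F_1\qquad\text{for all }t\in\R .
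\end{equation}

By Lemmas~\ref{lem:minimal} and~\ref{lem:taming} the differential $dF_s(x)$ is
invertible for all $x\in W$. In particular $F_s(x)=dF_s(x)x\neq0$. So $F_s$
induces a local diffeomorphism of the sphere of rays, hence a covering. Its
degree is $\pm1$, because it is homotopic to the map induced by $F_0$.
Therefore $F_s$ is a diffeomorphism of $W$.

By the same two lemmas the closed forms
$\omega_{s,r}=(1-r)\omega+rF_s^*\omega$ are symplectic for all $s,r\in[0,1]$.
Define vector fields $Y_{s,r}$ on $W$ by
\[
\omega_{s,r}(Y_{s,r},\cdot)=\lambda-F_s^*\lambda .
\]
They are invariant under dilations, so $|Y_{s,r}(x)|\leq C|x|$ for some
constant $C$. For fixed $s$ they thus generate an isotopy $\chi_{s,r}$,
$0\leq r\leq1$, of homogeneous diffeomorphisms of $W$ with
$\chi_{s,0}=\mathrm{id}$. Cartan's formula gives
$\partial_r(\chi_{s,r}^*\omega_{s,r})=0$. Hence
\[
\Psi_s=F_s\circ\chi_{s,1},\qquad0\leq s\leq1,
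\]
is a smooth family of homogeneous symplectomorphisms of $(W,\omega)$.

For $s=0$ the vector fields $Y_{0,r}$ are linear, so $\Psi_0\in\Sp(2n)$. For
$s=1$ the forms $\lambda$ and $F_1^*\lambda$ are $\phi_t$-invariant, the latter
by \eqref{eq:equivariance}. So $\chi_{1,1}$ commutes with $\phi_t$, and
$\Psi_1\circ\phi_t=R(t)\circ\Psi_1$. Now $R(t)$ is the Hamiltonian flow of
$Q=\frac12\sum_j\alpha_j|z_j|^2$, and $\Psi_1$ preserves $\lambda$. It follows
that
\[
H=\lambda(X_H)=\lambda(X_Q)\circ\Psi_1=Q\circ\Psi_1 .
\]
Thus $\Psi_1$ maps $\Sigma$ onto the boundary of the ellipsoid $\{Q\leq1\}$.

Finally, join the identity to $\Psi_0$ in $\Sp(2n)$ and continue with
$\Psi_s$. After reparametrization this is a smooth isotopy from the identity to
$\Psi_1$ which preserves $\lambda$. Its velocity field $Z_s$ is therefore
Hamiltonian, with Hamiltonian $\lambda(Z_s)$. Multiply this Hamiltonian by a
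function with compact support in $W$ which equals $1$ near the compact set
swept out by $\Sigma$. The resulting Hamiltonian diffeomorphism $\psi$ of
$\R^{2n}$ agrees with $\Psi_1$ near $\Sigma$. Hence $\psi(K)=\{Q\leq1\}$, and
$\psi^*\lambda=\lambda$ near $\Sigma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:zoll}]
By Proposition~\ref{prop:symmetric} the map $\phi_{T/q}$ is multiplication by
$e^{2\pi i/q}$, and $T/q\leq\sys(K)/2$. So Theorem~\ref{thm:linear} applies.
In its proof no change of coordinates is needed, and all $\alpha_j$ equal
$2/q$. Hence $\psi(K)$ is a ball. Since $\psi$ conjugates the Reeb flows, this
ball is $B(T)$.
\end{proof}

\begin{rem}[The role of the symmetry]\label{rem:symmetry}
For an arbitrary convex Zoll domain, Lemma~\ref{lem:clarke} still holds with
$g=1$ and $\tau=T$. But $P$ is then defined only on functions of mean zero, and
the test functions $e^{-imt}A\xi$ in the proof of Proposition~\ref{prop:key}
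need not have mean zero. The symmetry removes this constraint.
\end{rem}

\begin{proof}[Proof of Corollary~\ref{cor:equivalences}]
Ginzburg, G\"urel and Mazzucchelli \cite{GGM} proved that $(1)$ and $(2)$ are
equivalent for every strongly convex domain. On any closed manifold, a local
maximizer of the systolic ratio is Zoll \cite{APB}, and a Zoll form is a local
maximizer in the $C^3$-topology \cite{AB}. So $(1)$ and $(3)$ are equivalent.
Theorem~\ref{thm:zoll} shows that $(1)$ implies $(4)$. Conversely, a
symplectomorphism of $\R^{2n}$ preserves characteristics and the integral of
$\lambda$ over closed curves, so $(4)$ implies $(1)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:capacities}]
By \cite{ABE} all normalized capacities coincide on smooth domains in some
$C^2$-neighborhood of the ball. The diffeomorphism $\psi$ of
Theorem~\ref{thm:zoll} maps domains that are sufficiently $C^2$-close to $K$
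into this neighborhood, and it preserves every capacity.
\end{proof}

\section{Appendix}\label{sec:appendix}

We supply the proof of the dual action principle used in
Section~\ref{sub:dual}.

\begin{proof}[Proof of Lemma~\ref{lem:clarke}]
Let $N=\ker(1-g)$. It is a complex subspace, and $N^\perp$ is the image of
$1-g$. Let $\cU\subset L^2([0,\tau],\R^{2n})$ be the orthogonal complement of
the constant functions with values in $N$. The map $y\mapsto-J\dot y$ sends the
$g$-paths onto $\cU$ and has kernel $N$. For $u\in\cU$ let $Pu$ be the unique
preimage of $u$ that lies in $\cU$. The operator $P$ is compact and symmetric.
Both functionals depend only on $u=-J\dot y$, and we write
\[
\cA(u)=\tfrac12(Pu,u),\qquad\cE(u)=\int_0^\tau H^*(u)\,dt .
\]
The set $\{\cE\leq1\}\subset\cU$ is closed, convex and bounded, and $\cA$ is
weakly continuous on it. So $\cA$ attains a maximum $\mu$ on this set, and
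$\cA\leq\mu\cE$ on $\cU$ by homogeneity. If $\mu<1$, then $\cA(u)<\cE(u)$ for
all $u\neq0$ and both claims follow. Assume that $\mu\geq1$, and let $u\neq0$
be any element with $\cA(u)=\mu\cE(u)$. A maximizer is such an element.

For $v\in\cU$ and $0<s\leq1$, convexity of $\cE$ gives
\[
\cA\bigl(u+s(v-u)\bigr)\leq\mu\,\cE\bigl(u+s(v-u)\bigr)
\leq\cA(u)+s\mu\bigl(\cE(v)-\cE(u)\bigr).
\]
Letting $s\to0$ we find
\begin{equation}\label{eq:variation}
(Pu,v-u)\leq\mu\bigl(\cE(v)-\cE(u)\bigr).
\end{equation}
Choose $c\in N$ minimizing $\int_0^\tau H(Pu+c)\,dt$, and consider the $g$-path
$z=(Pu+c)/\mu$. By the choice of $c$, the function $v=\nabla H(z)$ lies in
$\cU$. As $c$ is orthogonal to $\cU$, inequality \eqref{eq:variation} for this
$v$ becomes
\[
\int_0^\tau\bigl(H^*(u)+H(z)-\langle u,z\rangle\bigr)\,dt\leq
\int_0^\tau\bigl(H^*(v)+H(z)-\langle v,z\rangle\bigr)\,dt=0 .
\]
By \eqref{eq:fenchel} we get $u=\nabla H(z)$ almost everywhere, that is,
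$\mu\dot z=X_H(z)$. Hence $z(t)=\phi_{t/\mu}(z(0))$ with $z(0)\neq0$, and
$\phi_{\tau/\mu}(z(0))=gz(0)$. The hypothesis of the lemma forces $\mu=1$, which
proves the inequality. If $N=0$, then $z=Pu$ is the only $g$-path with
$-J\dot z=u$, and we have just seen that it is an orbit of $X_H$. The zero path
is an orbit as well, so the statement about equality follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AB}
A.~Abbondandolo and G.~Benedetti, \emph{On the local systolic optimality of
Zoll contact forms}, Geom. Funct. Anal. \textbf{33} (2023), 299--363.

\bibitem{ABE}
A.~Abbondandolo, G.~Benedetti and O.~Edtmair, \emph{Symplectic capacities of
domains close to the ball and Banach--Mazur geodesics in the space of contact
forms}, Duke Math. J. \textbf{174} (2025), 1567--1646.

\bibitem{ABHS}
A.~Abbondandolo, B.~Bramham, U.~L.~Hryniewicz and P.~A.~S.~Salom\~ao,
\emph{Sharp systolic inequalities for Reeb flows on the three-sphere}, Invent.
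Math. \textbf{211} (2018), 687--778.

\bibitem{AK}
A.~Akopyan and R.~Karasev, \emph{Estimating symplectic capacities from lengths
of closed curves on the unit spheres}, arXiv:1801.00242.

\bibitem{APB}
J.~C.~\'Alvarez Paiva and F.~Balacheff, \emph{Contact geometry and isosystolic
inequalities}, Geom. Funct. Anal. \textbf{24} (2014), 648--669.

\bibitem{AKO}
S.~Artstein-Avidan, R.~Karasev and Y.~Ostrover, \emph{From symplectic
measurements to the Mahler conjecture}, Duke Math. J. \textbf{163} (2014),
2003--2022.

\bibitem{Bochner}
S.~Bochner, \emph{Compact groups of differentiable transformations}, Ann. of
Math. (2) \textbf{46} (1945), 372--381.

\bibitem{BW}
W.~M.~Boothby and H.~C.~Wang, \emph{On contact manifolds}, Ann. of Math. (2)
\textbf{68} (1958), 721--734.

\bibitem{BG}
C.~P.~Boyer and K.~Galicki, \emph{Sasakian geometry}, Oxford University Press,
2008.

\bibitem{Clarke}
F.~H.~Clarke, \emph{A classical variational principle for periodic Hamiltonian
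trajectories}, Proc. Amer. Math. Soc. \textbf{76} (1979), 186--188.

\bibitem{CGM}
D.~Cristofaro-Gardiner and M.~Mazzucchelli, \emph{The action spectrum
characterizes closed contact 3-manifolds all of whose Reeb orbits are closed},
Comment. Math. Helv. \textbf{95} (2020), 461--481.

\bibitem{Duren}
P.~Duren, \emph{Harmonic mappings in the plane}, Cambridge University Press,
2004.

\bibitem{GGM}
V.~L.~Ginzburg, B.~Z.~G\"urel and M.~Mazzucchelli, \emph{On the spectral
characterization of Besse and Zoll Reeb flows}, Ann. Inst. H. Poincar\'e C
Anal. Non Lin\'eaire \textbf{38} (2021), 549--576.

\bibitem{HO}
P.~Haim-Kislev and Y.~Ostrover, \emph{A counterexample to Viterbo's
conjecture}, arXiv:2405.16513.

\bibitem{Hall}
R.~R.~Hall, \emph{On an inequality of E.~Heinz}, J. Analyse Math. \textbf{42}
(1982/83), 185--198.

\bibitem{JL}
R.~Jin and G.~Lu, \emph{Generalizations of Ekeland--Hofer and Hofer--Zehnder
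symplectic capacities and applications}, arXiv:1903.01116.

\bibitem{KL}
M.~Kegel and C.~Lange, \emph{A Boothby--Wang theorem for Besse contact
manifolds}, Arnold Math. J. \textbf{7} (2021), 225--241.

\bibitem{MR}
M.~Mazzucchelli and M.~Radeschi, \emph{On the structure of Besse convex
contact spheres}, Trans. Amer. Math. Soc. \textbf{376} (2023), 2125--2153.

\bibitem{Moser}
J.~Moser, \emph{On the volume elements on a manifold}, Trans. Amer. Math. Soc.
\textbf{120} (1965), 286--294.

\bibitem{Taubes}
C.~H.~Taubes, \emph{The Seiberg--Witten and Gromov invariants}, Math. Res.
Lett. \textbf{2} (1995), 221--238.

\end{thebibliography}

\end{document}
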